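\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amscd,parskip,hyperref}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Ho}{\mathcal{H}_\bullet(k)}
\newcommand{\Hc}{\mathcal{H}_\bullet^{\P^1}(k)}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Pair}{\mathrm{Pair}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\fib}{\operatorname{fib}}
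\DeclareMathOperator*{\colim}{colim}
\newcommand{\vphi}{\varphi}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{A recognition principle for $\P^1$-loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic zero, we characterize the $\P^1$-loop spaces of unstable motivic homotopy theory by a structure indexed by configurations on the affine line. This structure is a translation-invariant factorization space whose labels can be carried through collisions. The $\infty$-category of such structures is equivalent to the one generated under colimits by $\P^1$-suspensions, with no connectivity or nilpotence hypothesis. We first deloop, over any perfect field, a richer structure indexed by all nowhere dense closed subsets of smooth schemes. We then use critical points of functions to show that every structure on the line extends uniquely to the richer one.
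\end{abstract}

\maketitle

\section{Introduction}
By a theorem of May, a connected space is a double loop space precisely when configurations of little squares in the plane act on it \cite{May72}. In motivic homotopy theory, $\P^1$ replaces the $2$-sphere and $\A^1$ replaces the plane, so one expects configurations on the line to recognize $\P^1$-loop spaces. In notes from 2000 on the delooping problem, Voevodsky called the unstable setting ``the most interesting but also the most difficult case'' \cite{Voe00}. Infinite $\P^1$-loop spaces have since been characterized by framed correspondences \cite{GP21,EHKSY21}, and there is a $\P^1$-Freudenthal theorem \cite{ABH23}, but the problem for a single loop has remained open. Igieobo, McKean, Sanchez, Taylor, and Wickelgren took a step toward it by attaching to each finite set $D\subset\A^1(k)$ an operation $\sum_D$ on $\Omega_{\P^1}\P^1$ \cite{IMSTW24}. We place their operations in a structure that solves the problem in characteristic zero.

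Let $S$ be a smooth $k$-scheme, and let $C$ be $\A^1_S$ or a scheme \'etale over it. A \emph{configuration} is a closed subset $Z\subset C$ with finite fibers over $S$; its points are allowed to collide. A \emph{configuration algebra} $F$ (see Definition~\ref{def:alg}) assigns to each configuration a space $F(C,Z)$ of \emph{labelings}. It is functorial for base change, \'etale restriction, translation, and enlargement of $Z$, and it satisfies three axioms.
\begin{itemize}
\item[(A1)] Labelings are local on the configuration for the Nisnevich topology.
\item[(A2)] A labeling of $Z$ that is trivial away from a closed subset $D$ is the same as a labeling of $D$.
\item[(A3)] If $Z$ moves in a family while a closed subset $D$ stands still, then a labeling of the moving part and a compatible initial labeling extend uniquely to the whole family.
\end{itemize}
The \emph{underlying space} of $F$ is the space of labelings of one point, $X(S)=F(\A^1_S,0)$. Axiom (A3) lets a stationary point absorb and emit labels, which provides sums and inverses. A pointed motivic space $Y$ gives the presheaf
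\begin{equation}\label{eq:R}
RY(C,Z):=\fib\big(Y(C)\to Y(C-Z)\big),
\end{equation}
whose underlying space is $\Omega_{\P^1}Y$. Let $\Hc$ be the full subcategory of pointed motivic spaces generated under colimits by $\P^1$-suspensions.

\begin{thm}\label{thm:main}
Let $k$ be a field of characteristic zero. A pointed motivic space over $k$ is a $\P^1$-loop space if and only if it is the underlying space of a configuration algebra. More precisely, $R$ is an equivalence from $\Hc$ to the $\infty$-category of configuration algebras, with inverse
\[BF=\colim_{(C,Z)\to F}C/(C-Z).\]
\end{thm}

The only symmetries of the line in the definition are translations. A labeling cannot be pulled back along $t\mapsto ut$ or $t\mapsto t^2$. The theorem nevertheless shows that every endomorphism of $\P^1$ acts on the underlying space. It also characterizes Morel's contracted sheaves $G_{-1}=\Omega_{\Gm}G$ by conditions on sets.

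\begin{cor}\label{cor:contraction}
In characteristic zero, a sheaf of pointed sets is the contraction of a strongly $\A^1$-invariant sheaf of groups if and only if it underlies a set-valued configuration algebra.
\end{cor}

The proof of Theorem~\ref{thm:main} has two parts. The axioms still make sense when configurations are replaced by all \emph{pairs} $(U,Z)$, with $U$ smooth and $Z$ closed and nowhere dense, and translations are replaced by all maps. The first part deloops this richer structure, in any characteristic.

\begin{thm}\label{thm:pairs}
If $k$ is perfect, then $R$ is an equivalence from $\Hc$ to the $\infty$-category of algebras on pairs.
\end{thm}

The value of the delooping on a scheme $V$ is built from labelings on smooth schemes containing $V$. The difficulty is Nisnevich descent. Given a divisor in $V$, we dilate the ambient schemes until they become affine spaces over the divisor, at which point (A3) applies.

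The second part extends a configuration algebra to all pairs. Here one must pass from labeling the zero of a linear function $t+a$ to labeling the zeros of an arbitrary function $\vphi$. The obstruction lies at the critical points of $\vphi$. These stand still in the family $\vphi+\lambda$, while the zeros move away from them, and (A3) removes the obstruction.

Several ideas are borrowed. The first two axioms are modeled on the factorization spaces of Beilinson and Drinfeld \cite{BD04} and on Lurie's description of $E_n$-algebras as locally constant factorization algebras \cite[\S5.5.4]{Lur17}. The third is an algebraic form of the fibration property behind the scanning arguments of Segal and McDuff \cite{Seg73,McD75}. Our delooping resembles the first stage of Levine's homotopy coniveau tower \cite{Lev08}. We also use his tubular neighborhoods, and Lemma~\ref{lem:sp} is an unstable counterpart of his results for $S^1$-spectra \cite{Lev07}. As in Segal's machine \cite{Seg74}, our algebras are presheaves satisfying conditions. We do not construct an operad, and we do not treat $n$-fold $\P^1$-loop spaces for $1<n<\infty$.

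\subsection{Outline}
Section~\ref{sec:notation} fixes conventions and states the results we cite. In Section~\ref{sec:algebras}, we define algebras, recover the operations $\sum_D$, and show that $RY$ is an algebra. Section~\ref{sec:pairs} proves Theorem~\ref{thm:pairs}. Section~\ref{sec:germs} develops tools for deforming germs of maps along a configuration. We use them in Section~\ref{sec:extension} to extend configuration algebras to pairs, and we finish the proof of Theorem~\ref{thm:main} in Section~\ref{sec:proof}.

\section{Terminology and notation}\label{sec:notation}
Throughout, $k$ is perfect, and $\Sm_k$ is the category of smooth separated $k$-schemes of finite type. Presheaves take values in spaces unless we say otherwise, and limits and colimits are homotopical. We evaluate presheaves on henselizations by taking colimits. We write $\Ho$ for the $\infty$-category of pointed $\A^1$-invariant Nisnevich sheaves on $\Sm_k$, and $\Sing P=|P(-\times\Delta^\bullet)|$ for the $\A^1$-localization of a presheaf $P$.

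The subcategory $\Hc$ is generated by the spaces $\P^1\wedge V_+$ with $V\in\Sm_k$. Its inclusion has a right adjoint $\kappa$. For formal reasons, $\Omega_{\P^1}$ inverts the counit $\kappa Y\to Y$ and is conservative on $\Hc$.

A \emph{neighborhood} of a closed subset $D\subset U$ is an \'etale map $N\to U$ that is an isomorphism over $D$. We identify $D$ with its preimage. By \emph{excision}, a Nisnevich sheaf on $U$ that is trivial over $U-D$ has the same sections over $U$ and over $N$.

\subsection{Pairs and configurations}
\begin{defn}
A \emph{pair} $(U,Z)$ consists of $U\in\Sm_k$ and a nowhere dense closed subset $Z$. A morphism $(U',Z')\to(U,Z)$ is a map $\phi:U'\to U$ with $\phi^{-1}Z\subset Z'$. This defines the category $\Pair$.
\end{defn}

\begin{defn}
A \emph{curve} $C/S$ is an \'etale map $C\to\A^1_S$ in $\Sm_k$, with $S\in\Sm_k$. Its coordinate is denoted $t$. A morphism $C'/S'\to C/S$ consists of a map $S'\to S$, a function $a\in\cO(S')$, and a map $\phi:C'\to C$ over $S'\to S$ with $\phi^*t=t+a$.

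A \emph{configuration} on $C$ is a closed subset that is quasi-finite over $S$. The category $\Conf$ consists of curves with a configuration, and of those morphisms of curves that are morphisms of pairs. Let $u:\Conf\to\Pair$ be the forgetful functor.
\end{defn}

We regard $C\times V$ as a curve over $S\times V$. A neighborhood of a configuration is a morphism $N/T\to C/S$ such that $T\to S$ is \'etale and $N\to C$ is a neighborhood.

\subsection{Cartesian squares}
We will often use the following two principles.
\begin{itemize}
\item[(C)] If all naturality squares of a map of diagrams of spaces $P_i\to Q_i$ are cartesian, then each $P_i\to Q_i$ is a base change of $\colim P_i\to\colim Q_i$ \cite[Theorem 6.1.3.9]{Lur09}. For simplicial diagrams, it suffices to check the squares given by vertices.
\item[(P)] Consider a square comparing two restriction maps, each of which removes a closed subset $D$ or its preimage. For $D_1\subset D$ closed, it is obtained by stacking the square for $D_1$ on the square for $D-D_1$, formed in the complement of $D_1$. If the square for $D-D_1$ is cartesian, then the square for $D$ is cartesian exactly when the square for $D_1$ is. By noetherian induction, to treat all $D$ it therefore suffices to treat some nonempty open part of each nonempty $D$.
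\end{itemize}

\subsection{Cited results}
We need the following standard facts.
\begin{itemize}
\item[(F1)] Zariski locally, a smooth closed subscheme $D\subset U$ of codimension $c$ has a neighborhood that is also a neighborhood of the zero section of $\A^c_D$ \cite[\S3, proof of Theorem 2.23]{MV99}.
\item[(F2)] (Gabber) Zariski locally, every pair is a neighborhood of a closed subset $Z\subset\A^1_S$ that is finite over some $S\in\Sm_k$ \cite{CHK97,HK20}.
\item[(F3)] (Weierstrass preparation) Let $S$ be henselian local, and let $A$ be the henselization of $\A^1_S$ at the origin of the closed fiber. A closed subset $Z\subset A$ not containing the closed fiber lies in the zero locus of a Weierstrass polynomial. Hence $Z$ is finite over $S$, closed in $\A^1_S$, and disjoint from $\{t=1\}$, and $A$ is a limit of neighborhoods of $Z$ in $\A^1_S$.
\item[(F4)] (Morel) If $Y\in\Ho$ is connected as a sheaf, then so is $\Omega_{\Gm}Y$, and $\pi_1\Omega_{\Gm}Y\cong(\pi_1Y)_{-1}$ \cite[Theorem 6.13]{Mor12}. For any $Y\in\Ho$, the component of the base point is a motivic space and $\pi_1Y$ is strongly $\A^1$-invariant; see \cite[\S1]{Bac24}.
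\item[(F5)] A presheaf on smooth affine schemes is a Nisnevich sheaf if it is trivial on $\emptyset$ and sends to cartesian squares the squares formed by $V_h\subset V$ and an affine neighborhood of $\{h=0\}$, for $h\in\cO(V)$ \cite[Proposition 2.3.2 and \S3]{AHW17}. This criterion can be applied to the affine \'etale schemes over one affine scheme at a time.
\end{itemize}

The next lemma is a well-known consequence of (F2).

\begin{lem}\label{lem:generic}
A section of $Y\in\Ho$ that is trivial on a dense open subset is Zariski locally trivial.
\end{lem}
\begin{proof}
By (F2) and excision, we may take a section on $\A^1_S$ that is trivial off a subset finite over $S$. It extends to a section on $\P^1_S$ that is trivial at $\infty$. Now use $\A^1$-invariance on each of the two standard charts.
\end{proof}

\section{Configuration algebras}\label{sec:algebras}
Let $F$ be a presheaf on $\Conf$ or on $\Pair$. Let $\phi:(U',Z')\to(U,Z)$ be a morphism, let $D\subset Z$ be closed, and put $D'=\phi^{-1}D$. We say that $\phi$ is \emph{exact along $D$} if the square
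\[\begin{CD}
F(U,Z)@>>>F(U',Z')\\
@VVV@VVV\\
F(U-D,Z-D)@>>>F(U'-D',Z'-D')
\end{CD}\]
is cartesian. The fiber of the left map over $\sigma$ is the space of \emph{extensions of $\sigma$ across $D$}. Exactness says that $\phi$ preserves all of these spaces.

\begin{defn}\label{def:alg}
The presheaf $F$ is an \emph{algebra} if it satisfies the following axioms.
\begin{itemize}
\item[(A1)] Each $F(U,\emptyset)$ is contractible. For each $(U,Z)$, the presheaf $U'\mapsto F(U',Z\times_UU')$ on \'etale $U$-schemes is a Nisnevich sheaf. On $\Conf$, we also require that $F(C/S,Z)\to F(C/T,Z)$ be an equivalence whenever $C\to S$ factors through an \'etale map $T\to S$.
\item[(A2)] For $D\subset Z$ closed, $F(U,D)\to F(U,Z)\to F(U-D,Z-D)$ is a fiber sequence. That is, $(U,Z)\to(U,D)$ is exact along $D$.
\item[(A3)] Let $(U,D)$ be an object, let $W$ be a neighborhood of $D\times\A^m$ in $U\times\A^m$, and let $Z\supset D\times\A^m$ be closed in $W$. If $(W,Z)$ and its fiber $(W_0,Z_0)$ over $0\in\A^m$ are objects, then $(W_0,Z_0)\to(W,Z)$ is exact along $D\times\A^m$.
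\end{itemize}
Algebras form full subcategories $\Alg(\Conf)$ and $\Alg(\Pair)$ of presheaves. Objects of the first are \emph{configuration algebras}. In either case, the \emph{underlying space} is $X(S)=F(\A^1_S,0)$.
\end{defn}

The maps $F(U,\emptyset)\to F(U,Z)$ provide base points, and $X$ is a pointed motivic space by (A1) and (A3). Restriction along $u$ preserves algebras. By (A1), the extensions of a labeling across $D$ form a Nisnevich sheaf on $U$ that is trivial off $D$, which we may regard as a sheaf on $D$.

\begin{lem}\label{lem:exact}
Let $F$ be an algebra, and let $D\subset Z\subset Z'$ be closed subsets of $U$ defining objects. The following morphisms to $(U,Z)$ are exact along $D$: the morphism from $(U,Z')$, any neighborhood of $D$, and the projection from $U\times\A^m$. In the last two cases, the source carries the preimage of $Z$.
\end{lem}
\begin{proof}
In the first case, (A2) identifies both rows of the square with inclusions of fibers over the base point of $F(U-Z,Z'-Z)$. The second case is excision for the sheaf of extensions. The third follows by pasting, since the zero section is exact by (A3) and its composite with the projection is the identity.
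\end{proof}

\begin{ex}[The $D$-sum]
If $D\to S$ is \'etale, then (A1) and translation give $F(C,D)\simeq X(D)$. In particular, $F(\A^1_k,D)\simeq X(k)^n$ for $D=\{r_1,\ldots,r_n\}\subset\A^1(k)$. Slide the last point along $r_n+\lambda(r_1-r_n)$, carrying its label by translation, and keep the others still. Axiom (A3) extends a given labeling over this family, and at $\lambda=1$ we obtain a labeling of $D-\{r_n\}$. Repeating this gives an operation $X(k)^n\to X(k)$.

When $F=RY$, a labeling of $D$ determines a loop $\P^1\to\P^1/(\P^1-D)\to Y$, whose class does not change as the points slide. For $Y=\P^1$, our operation is therefore the $D$-sum of \cite{IMSTW24}.
\end{ex}

\subsection{Loop spaces are algebras}
Formula \eqref{eq:R} defines $RY$ on all pairs. Axioms (A1) and (A2) are immediate. Axiom (A3) requires an argument, because a labeling on $W$ need not come from $U\times\A^m$.

Fix a connected $Y\in\Ho$ and $c\geq1$. Define presheaves on $\Sm_k$ by
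\begin{align*}
Y_c^+(S)&=Y(\A^c_S),& T_c^+(S)&=\colim_WY(W),\\
Y_c(S)&=Y(\A^c_S-S),& T_c(S)&=\colim_WY(W-S),
\end{align*}
where $W$ runs over the neighborhoods of the zero section $S\subset\A^c_S$. By excision, restriction gives a cartesian square
\begin{equation}\label{eq:tube}
\begin{CD}
Y_c^+@>>>T_c^+\\
@VVV@VVV\\
Y_c@>>>T_c.
\end{CD}
\end{equation}

\begin{lem}\label{lem:surj}
Every section of $T_c$ lifts to $Y_c$ Nisnevich locally. In particular, every section of $T_1$ is Nisnevich locally trivial.
\end{lem}
\begin{proof}
Let $S$ be henselian local, and let $A$ and $A'$ be the henselizations of $\A^c_S$ and $\A^{c-1}_S$ at the closed point of $S$. The stalk of $T_c$ at $S$ is $Y(A-S)$. A point $y$ of this stalk is generically trivial, since $Y$ is connected. By Lemma~\ref{lem:generic}, it is trivial off a closed subset $Z\supset S$ that avoids the generic point of the closed fiber of $A\to A'$. By (F3), we can glue $y$ to the trivial section on $\A^1_{A'}-Z$. This gives a section on $\A^1_{A'}-S$ that is trivialized along $A'\times1$.

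Covering $\A^1_{A'}-S$ by $(A'-S)\times\A^1$ and $A'\times\Gm$, we obtain a motivic equivalence
\[\frac{\A^1_{A'}-S}{A'\times1}\simeq\frac{A'}{A'-S}\wedge\Gm.\]
By excision, the right side is unchanged when $A'$ is replaced by $\A^{c-1}_S$. Thus $y$ comes from $\A^c_S-S$. The last assertion follows because $Y_1$ is connected by (F4).
\end{proof}

\begin{lem}\label{lem:sp}
The map $T_c^+\to T_c$ is a base change of $Y_c^+\to Y_c$.
\end{lem}
\begin{proof}
We first show that $Y_1\to T_1$ is a motivic equivalence. Scaling the normal coordinate shows that $Y\simeq Y_1^+\to T_1^+$ is an $\A^1$-homotopy equivalence. Let $X$ be the common fiber of the columns of \eqref{eq:tube} for $c=1$. The map $X\to Y_1^+$ is null, because evaluation at $1$ retracts $Y_1^+\to Y_1$. Taking the fibers of $X\to Y_1^+$ and $X\to T_1^+$ therefore identifies $\Omega Y_1\to\Omega T_1$ with
\[X\times\Omega Y_1^+\to X\times\Omega T_1^+.\]
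The same scaling shows that this is a motivic equivalence. By Lemma~\ref{lem:surj}, $Y_1$ and $T_1$ are locally equivalent to the bar constructions of their loop groups, and the claim follows. In particular, evaluation at $1$ extends to a map $s:T_1\to Y$.

For general $c$, pull back along $\A^c\times\A^1\to\A^c$, $(v,\mu)\mapsto\mu v$, and regard $\mu$ as the normal coordinate. This gives compatible maps
\[T_c^+(S)\to T_1(\A^c_S),\qquad T_c(S)\to T_1(\A^c_S-S).\]
Composing with $s$ gives a map $r$ from the right column of \eqref{eq:tube} to the left column, which retracts \eqref{eq:tube}. For $y\in T_c(S)$, the fibers of the columns over $y$ and over $r(y)$ are Nisnevich sheaves on $S$. The map between them is an equivalence when $y$ lifts to $Y_c$, since \eqref{eq:tube} is cartesian. By Lemma~\ref{lem:surj}, it is always an equivalence.
\end{proof}

\begin{prop}\label{prop:necessary}
For every $Y\in\Ho$, the presheaf $RY$ is an algebra on $\Pair$. If $\Omega_{\P^1}$ inverts a map $Y\to Y'$, then so does $R$.
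\end{prop}
\begin{proof}
By Lemma~\ref{lem:generic}, $RY$ depends only on the component of the base point, so we may take $Y$ and $Y'$ connected. The map $RY(U,Z)\to RY(U-D,Z-D)$ is a base change of $Y(U)\to Y(U-D)$. For (A3), it therefore suffices to show that
\[\begin{CD}
Y(W)@>>>Y(W_0)\\
@VVV@VVV\\
Y(W-D\times\A^m)@>>>Y(W_0-D)
\end{CD}\]
is cartesian. By (P), (F1), and excision, we may assume that $D$ is smooth and that $W$ is a neighborhood of the zero section of $\A^c_S$, where $S=D\times\A^m$. The fibers of the columns are then fibers of $T_c^+\to T_c$ on $S$ and on $D$. They agree by Lemma~\ref{lem:sp}, since $Y_c^+$ and $Y_c$ are $\A^1$-invariant.

For the second assertion, we show that $Y(U)\to Y(U-D)$ is a base change of $Y'(U)\to Y'(U-D)$ for every pair $(U,D)$. By (P), we may assume that $D$ lies in a smooth divisor $\Sigma$. Applying (P) to $D\subset\Sigma$ reduces us to the case where $D$ is a smooth divisor. By (F1) and Lemma~\ref{lem:surj}, the map between the sheaves of extensions across $D$ is then locally $\Omega_{\P^1}Y\to\Omega_{\P^1}Y'$.
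\end{proof}

\section{Recognition principle, for pairs}\label{sec:pairs}
Let $\Sm^\square$ be the category of smooth affine schemes that admit an \'etale map to an affine space. Every smooth scheme has an open cover whose finite intersections lie in $\Sm^\square$. Consequently, motivic spaces are the same as $\A^1$-invariant Nisnevich sheaves on $\Sm^\square$, and maps of algebras can be computed on pairs $(U,Z)$ with $U\in\Sm^\square$.

Fix $F\in\Alg(\Pair)$. For $V\in\Sm^\square$, put
\begin{equation}\label{eq:Phi}
\Phi(V)=\colim_{V\to U,\ (U,Z)}F(U,Z),\qquad U\in\Sm^\square.
\end{equation}
This is the left Kan extension of $F$ along $(U,Z)\mapsto U$. Note that $V$ is allowed to map into $Z$. We will show that $\Sing\Phi$ is already a sheaf and that it deloops $F$.

\begin{defn}
A \emph{thickening} of $V$ is a pair $(U,Z)$ in which $U$ is an affine $V$-scheme with a section, admitting an \'etale $V$-map $y:U\to\A^N_V$ for some $N$. We always choose $y$ to vanish on the section. Let $\cI(V)$ be the category of thickenings, with morphisms over and under $V$.

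Let $h\in\cO(V)$ be a nonzerodivisor with zero locus $D$. Let $\cI_h(V)$ be the full subcategory of thickenings for which $Z$ contains $U_D=U\times_VD$ and $y$ can be chosen to be a neighborhood of $\A^N_D$.
\end{defn}

The forgetful functor from $\cI(V)$ to the category of all $(V\to U,Z)$ has the right adjoint $(U,Z)\mapsto(V\times U,V\times Z)$. Thus \eqref{eq:Phi} can be computed over $\cI(V)^{\mathrm{op}}$. The next lemma computes $\Phi(V)$ and $\Phi(V_h)$ over one category.

\begin{lem}\label{lem:cofinal}
The restriction $\Phi(V)\to\Phi(V_h)$ is the colimit over $\cI_h(V)^{\mathrm{op}}$ of the maps $F(U,Z)\to F(U_h,Z_h)$.
\end{lem}
\begin{proof}
For a thickening $U$ of $V$ whose section has ideal $I$, define the dilatation
\[\delta U=\operatorname{Spec}\cO(U)[I/h],\]
as in \cite[\S3.2]{BLR90}. Equip it with the preimage of $Z\cup U_D$ and with the lift of the section. The natural map $\delta U\to U$ is an isomorphism over $V_h$. Away from the section, $\delta$ simply inverts $h$. Near the section we have $I=(y)$, so there $\delta U$ is the base change of $U\to\A^N_V$ along multiplication by $h$. Hence $y/h:\delta U\to\A^N_V$ is a neighborhood of $\A^N_D$, and $\delta$ is a functor $\cI(V)\to\cI_h(V)$. Its iterates satisfy $\cO(\delta^sU)=\cO(U)[I/h^s]$.

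We apply Quillen's Theorem A to the functors from $\cI_h(V)$ to $\cI(V)$ and to $\cI(V_h)$. For $U'\in\cI(V)$, the category of maps $U\to U'$ with $U\in\cI_h(V)$ is contracted by the natural zigzag $U\leftarrow\delta U\to\delta U'$. This handles the first functor.

Now let $(U',Z')\in\cI(V_h)$. We claim that it is the restriction of some $U_0\in\cI_h(V)$. Let $I'$ be the ideal of its section. Since $y$ is a basis of $I'/I'^2$, we can choose generators $z_1,\ldots,z_M\in I'^2$ of $\cO(U')$ over $\cO(V_h)[y]$. They satisfy equations $z=q(y,z)$, with polynomials $q_j\in(y,z)^2$. Along the zero section, both $U'$ and the scheme $\{z=q\}$ are \'etale over $\A^N_{V_h}$. They therefore agree on the nonvanishing locus of some polynomial $w\in1+(y,z)$.

Substitute $y=h^r\bar y$ and $z=h^r\bar z$. For $r$ large, the polynomials $\bar q=h^{-r}q$ and $w-1$ lie in $h\,\cO(V)[\bar y,\bar z]$. The $V$-scheme $\{\bar z=\bar q\}$ then has fiber $\A^N_D$ over $D$. Along this fiber, it is \'etale over $\A^N_V$ and $w$ is invertible. So the closure $U_0$ of $U'$ in $\{\bar z=\bar q\}$ contains an open neighborhood of this fiber, and $\bar y:U_0\to\A^N_V$ is a neighborhood of $\A^N_D$. Equipping $U_0$ with $Z'\cup(U_0)_D$ and the zero section proves the claim.

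Finally, consider the category of $U\in\cI_h(V)$ with a morphism $g:U_h\to U'$. The functions $g^*\bar y$ and $g^*\bar z$ lie in $I/h^s$ for $s$ large, so $g$ extends uniquely to $\delta^sU\to U_0$. Our category is thus the increasing union of the full subcategories on which a given $s$ works. The zigzag $U\leftarrow\delta^sU\to U_0$ shows that the inclusion of each of them is null-homotopic. Hence the category is weakly contractible.
\end{proof}

\begin{lem}\label{lem:transition}
Every morphism $f:(U_1,Z_1)\to(U_2,Z_2)$ in $\cI_h(V)$ is exact along $(U_2)_D$.
\end{lem}
\begin{proof}
Choose neighborhoods $y_i:U_i\to\A^{N_i}_V$ of $\A^{N_i}_D$. By Lemma~\ref{lem:exact}, we may assume $Z_1=f^{-1}Z_2$. Factor $f$ through its graph in $W=U_1\times_VU_2$, equipped with the preimage of $Z_2$. The map $W\to U_2$ is a neighborhood $W\to\A^{N_1}\times U_2$ followed by a projection, so it is exact by Lemma~\ref{lem:exact}.

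The map $W\to U_1\times\A^{N_2}$ with second component $y_2-y_2\circ f$ is a neighborhood of $(U_1)_D\times\A^{N_2}$. The graph is open and closed in its fiber over $0$. The rest of that fiber misses $W_D$ and can be deleted by excision. The graph is then exact by (A3).
\end{proof}

\begin{prop}\label{prop:deloop}
The presheaf $\Sing\Phi$ is a pointed motivic space, and the natural map $F\to R(\Sing\Phi)$ is an equivalence.
\end{prop}
\begin{proof}
For $(U,Z)\in\cI_h(V)$, consider the diagram
\begin{equation}\label{eq:key}
\begin{CD}
F(U,Z)@>>>\Phi(V)@>>>\Sing\Phi(V)\\
@VVV@VVV@VVV\\
F(U_h,Z_h)@>>>\Phi(V_h)@>>>\Sing\Phi(V_h).
\end{CD}
\end{equation}
The left square is cartesian by Lemmas~\ref{lem:cofinal} and~\ref{lem:transition} and (C). Moreover, every point of $\Phi(V_h)$ or of $\Sing\Phi(V_h)$ comes from some $(U,Z)$.

An object of $\cI_h(V\times\Delta^m)$ becomes an object of $\cI_h(V)$ when we restrict its section to a vertex. Comparing the two resulting left squares shows that restriction to a vertex preserves the fibers of $\Phi(V\times\Delta^m)\to\Phi(V_h\times\Delta^m)$. By (C), the right square of \eqref{eq:key} is cartesian too.

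Let $V'\to V$ be an affine neighborhood of $D$. Then $U\times_VV'$ lies in $\cI_h(V')$ and is a neighborhood of $U_D$. By \eqref{eq:key} and Lemma~\ref{lem:exact}, $\Sing\Phi$ sends the square formed by $V_h$ and $V'$ to a cartesian square.

To allow zerodivisors in (F5), it remains to treat disjoint unions. Clearly $\Phi(\emptyset)$ is contractible. The functor $\cI(V_1\sqcup V_2)\to\cI(V_1)\times\cI(V_2)$ is fully faithful. Every object of the target is a retract of one in the image, because relative dimensions can be equalized by multiplying with an affine space. Hence $\Phi(V_1\sqcup V_2)\simeq\Phi(V_1)\times\Phi(V_2)$, and the same holds for $\Sing\Phi$. By (F5), $\Sing\Phi$ is a motivic space.

Taking $(U,Z)=(V,D)$ in \eqref{eq:key} shows that $F\to R(\Sing\Phi)$ is an equivalence on $(V,D)$. By (A1), it is an equivalence on every divisor. Any nowhere dense closed subset $Z$ lies locally in a divisor $D$, and $D-Z$ is a divisor in the complement of $Z$. The general case now follows from (A2).
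\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
A pointed map $\Sing\Phi\to Y$ to a motivic space is a natural family of pointed maps $F(U,Z)\to Y(U)$. Since $F(U-Z,\emptyset)$ is contractible, this is the same as a map $F\to RY$. Thus $F\mapsto\Sing\Phi$ is left adjoint to $R:\Ho\to\Alg(\Pair)$, and the unit is invertible by Proposition~\ref{prop:deloop}.

By Proposition~\ref{prop:necessary}, $R$ inverts $\kappa Y\to Y$, so the left adjoint takes values in $\Hc$. On that subcategory $R$ is conservative, because $\Omega_{\P^1}$ is. It is therefore an equivalence.
\end{proof}

\section{Aside on germs}\label{sec:germs}
From now on, $k$ has characteristic zero and $F$ is a configuration algebra. Define pointed presheaves on the category of curves by
\[\cF(C)=\colim_ZF(C,Z),\qquad\cG=\Sing\cF,\]
where $Z$ runs over the filtered set of configurations on $C$. For a presheaf $A$ on curves, write $\cG(A)$ for the space of maps $A\to\cG$. For a map $A'\to A$, write $\cG(A,A')$ for the fiber of $\cG(A)\to\cG(A')$.

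\begin{defn}
A \emph{marking} of a presheaf of sets $A$ on curves assigns to each $a\in A(C)$ a configuration $D_a$ on $C$, compatibly with pullback. Let $A^\circ\subset A$ be the subpresheaf on which $D_a$ is empty. A map $A'\to A$ preserving markings is \emph{exact} if the square
\[\begin{CD}
\cG(A)@>>>\cG(A')\\
@VVV@VVV\\
\cG(A^\circ)@>>>\cG(A'^\circ)
\end{CD}\]
is cartesian.
\end{defn}

Let $\Conf^=\subset\Conf$ consist of the morphisms with $\phi^{-1}D=D'$. A marked presheaf is the same as a presheaf of sets on $\Conf^=$, through $A(C,D)=\{a:D_a=D\}$. For any presheaf $P$ on $\Conf^=$, define its presheaf of \emph{germs} by
\[P^h(C,D)=\colim_NP(N,D),\]
a filtered colimit over the neighborhoods of $D$. Put $\Lambda P=\Sing(P^h)$, following \cite{Lev07}. The functor $P\mapsto P^h$ is the localization that inverts neighborhoods, and $\Sing$ preserves its local objects. So $\Lambda$ is the localization that inverts both neighborhoods and $\A^1$-projections. We call the maps that it inverts \emph{germ equivalences}.

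\begin{prop}\label{prop:germ}
There is a natural equivalence $F(C,D)\simeq\cG(C,C-D)$. Every germ equivalence of marked presheaves is exact.
\end{prop}
\begin{proof}
Let $\pi$ be the map of presheaves on $\Conf^=$ given by $\cF(C)\to\cF(C-D)$. It is the filtered colimit of the maps $F(C,Z)\to F(C-D,Z-D)$ over $Z\supset D$, so its fiber is $F(C,D)$ by (A2).

By Lemma~\ref{lem:exact}, $\pi$ is a base change of $\pi^h$. By (A3), principle (C) applies to both $\pi$ and $\pi^h$ on $(C,D)\times\Delta^\bullet$. Hence $\pi$ is a base change of $\Sing\pi$, which proves the first assertion, and also of $\Lambda\pi$. Since $\cF(C-D)\to\cG(C-D)$ is surjective on components, $\Sing\pi$ is a base change of $\Lambda\pi$.

Mapping a marked presheaf $A$ into $\Sing\pi$ gives $\cG(A)\to\cG(A^\circ)$. For the target, this uses that $(C,a)\mapsto(C-D_a,a)$ is right adjoint to the inclusion of the category of elements of $A^\circ$ into that of $A$. Mapping a germ equivalence into the source or the target of $\Lambda\pi$ gives an equivalence. The second assertion follows.
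\end{proof}

\subsection{General position}
For $U\in\Sm_k$, let $\underline U(C)$ be the set of all maps $C\to U$. For a pair $(U,Z)$, let $U^Z\subset\underline U$ consist of those $g$ for which $g^{-1}Z$ is a configuration.

\begin{lem}\label{lem:gp}
Let $C/S$ be a curve, let $f:C\to\A^d$ be a map, and let $H\subsetneq\A^d$ be closed. Suppose that the common zero locus of $p_1,\ldots,p_r\in\cO(C)$ is a configuration. Then there are $v_1,\ldots,v_r\in k[t]^d$ such that the preimage of $H$ under $f+\sum p_iv_i$ is a configuration.
\end{lem}
\begin{proof}
Let $P$ be the affine space of tuples $v=(v_i)$ of degree less than $n$. Let $P'\subset C\times P$ be the locus at which the preimage of $H$ fails to be quasi-finite over $S\times P$. The fiber of $P'$ over a geometric point $x$ of $C$ consists of those $v$ that send the component through $x$ of the fiber of $C\to S$ into $H$.

On this component, choose $n$ points that have distinct values of $t$ and are not common zeros of the $p_i$. Evaluating $f+\sum p_iv_i$ at them gives a surjective affine map $P\to(\A^d)^n$. The fiber of $P'$ lies in the preimage of $H^n$, so it has codimension at least $n$. For $n>\dim C$, the image of $P'$ in $P$ is not dense, and it misses a rational point.
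\end{proof}

\begin{lem}\label{lem:moving}
Let $(U,Z)$ be a pair with an \'etale map $x:U\to\A^d$, and let $D\subset Z$ be the zero locus of $h_1,\ldots,h_r\in\cO(U)$. Mark $U^Z$ and $U^D$ by the preimage of $D$. Then $U^Z\subset U^D$ is a germ equivalence.
\end{lem}
\begin{proof}
We adapt the method of generic translation from \cite{Blo86}. Fix $(C,E)\in\Conf$. An $m$-simplex of $\Lambda(U^D)(C,E)$ is a germ of a map $g$ to $U$ along $E\times\Delta^m$, with $g^{-1}D=E\times\Delta^m$. Let $I$ be the ideal generated by the functions $h_i\circ g$.

Given $v_i\in k[t]^d$, there is a unique germ $g_v$ along $E\times\Delta^m\times\A^1$ that agrees with $g$ modulo $I^2$ and satisfies
\[x\circ g_v=x\circ g+\lambda\sum_i(h_i\circ g)^2\,v_i(t).\]
Here $t$ is pulled back from $C$, $\lambda$ is the coordinate on $\A^1$, and we use that $x$ is \'etale. By Nakayama's lemma, the functions $h_i\circ g_v$ again generate $I$. Thus $g\mapsto g_v$ preserves markings. It commutes with simplicial operators and is the identity at $\lambda=0$, so it induces a simplicial homotopy starting at the identity.

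Given finitely many simplices $g$, apply Lemma~\ref{lem:gp} to the disjoint union of their domains times $\{\lambda\neq0\}$, with $p_i=\lambda(h_i\circ g)^2$ and $H=\overline{x(Z)}$. We obtain one $v$ such that each $g_v$ lies in $U^Z$ over $\lambda\neq0$. The homotopy moves these simplices into $\Lambda(U^Z)$, and those that start there remain there. Every map from a finite simplicial pair to $(\Lambda(U^D),\Lambda(U^Z))(C,E)$ can therefore be compressed into the subspace. So the inclusion is a weak equivalence.
\end{proof}

\subsection{Constant labels}
The next lemma needs characteristic zero.

\begin{lem}\label{lem:strat}
Every nonempty configuration $D$ on $C/S$ has a nonempty open part with a neighborhood in which it lies in the zero locus of a function $\tau=t+a$, with $a$ a function on the base.
\end{lem}
\begin{proof}
Let $\xi$ be a generic point of $D$, lying over $s\in S$. The extension $k(\xi)/k(s)$ is finite and separable. So there is an \'etale map $T\to S$ with a point $s'$ over $s$ whose residue field is $k(\xi)$. After shrinking $T$, choose $a\in\cO(T)$ with $a(s')=-t(\xi)$. The point $(\xi,s')$ is a generic point of $D\times_ST$ with residue field $k(\xi)$, and $t+a$ vanishes there. A small enough open subset of $C\times_ST$ containing it is the required neighborhood.
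\end{proof}

For $V\in\Sm_k$, let $V^{\mathrm c}(C/S)=V(S)$. Its image in $\underline V$ consists of maps that are constant along the curve. Call $M\subset A\times\underline V$ \emph{open} if for each $a\in A(C)$ there is an open subset of $C\times V$ with the following property: for every curve $C'$ over $C$, the section $(a,g)$ lies in $M(C')$ exactly when $C'\to C\times V$ lands in that open subset.

\begin{lem}\label{lem:label}
Let $A$ be marked, let $M\subset A\times\underline V$ be open, and let $M^{\mathrm c}=M\times_{\underline V}V^{\mathrm c}$. With the markings pulled back from $A$, the map $M^{\mathrm c}\to M$ is exact.
\end{lem}
\begin{proof}
Writing $A$ as a colimit of representables, we may assume that $A$ is a curve marked by a configuration $D$. By (P) and Lemma~\ref{lem:strat}, we may further assume that $\tau=t+a$ vanishes on $D$. We show that $M^{\mathrm c}\to M$ is then a germ equivalence.

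Let $C'/S'$ be a curve over $A$, with induced configuration $D'$, and let $\Sigma=\{\tau=0\}\subset C'$. The map $\tau:C'\to\A^1_{S'}$ is \'etale. Hence there is a unique germ along $D'\times\A^1$ of an $S'$-map $m:C'\times\A^1\to C'$ that is the projection on $\Sigma\times\A^1$ and satisfies $\tau\circ m=\lambda\tau$. Since $m$ fixes $D'$ and $M$ is open, $g\mapsto g\circ m$ is a natural $\A^1$-homotopy on $M^h$. It is the identity at $\lambda=1$.

At $\lambda=0$, the germ $m$ is a retraction onto $\Sigma$. Now $\Sigma$ is \'etale over $S'$, and every neighborhood $N/T$ of $D'$ is refined by one with base $\Sigma_N=\Sigma\times_{C'}N$: take $N\times_T\Sigma_N$ and delete the off-diagonal part of $\Sigma_N\times_T\Sigma_N$. It follows that $(M^{\mathrm c})^h$ is the subpresheaf of $M^h$ of germs that factor through the retraction. The homotopy fixes this subpresheaf and deforms $M^h$ into it.
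\end{proof}

\section{From the line to all pairs}\label{sec:extension}
Let $\tilde F=u_*F$ be the right Kan extension of $F$ to $\Pair$. In the limit defining $\tilde F(U,Z)$, it suffices to use the maps $g:(C,D)\to(U,Z)$ with $D=g^{-1}Z$, since these form a reflective subcategory. By Proposition~\ref{prop:germ},
\begin{equation}\label{eq:tilde}
\tilde F(U,Z)\simeq\lim_{g\in U^Z(C)}F(C,g^{-1}Z)\simeq\cG\big(U^Z,\underline{U-Z}\big).
\end{equation}

\begin{prop}\label{prop:tilde}
The presheaf $\tilde F$ is an algebra on $\Pair$.
\end{prop}
\begin{proof}
For $U'\to U$ \'etale, the value of $\tilde F$ on $U'$ is the limit over $g\in U^Z(C)$ of the values of $F$ on the curves $C\times_UU'$. This gives (A1). The other axioms are now Zariski local on $U$, so assume that $U\in\Sm^\square$.

For $D\subset Z$ closed, mark $U^Z$ by the preimage of $D$. By \eqref{eq:tilde}, the map $\tilde F(U,Z)\to\tilde F(U-D,Z-D)$ is a base change of $\cG(U^Z)\to\cG((U^Z)^\circ)$. Hence a morphism $(U',Z')\to(U,Z)$ is exact along $D$ whenever $U'^{Z'}\to U^Z$ is a germ equivalence. Axiom (A2) now follows from Lemma~\ref{lem:moving}.

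For (A3), we need $W_0^{Z_0}\to W^Z$ to be a germ equivalence. By Lemma~\ref{lem:moving}, we may replace it by $W_0^D\to W^{D\times\A^m}$. On germs, this is the zero section $U^D\to U^D\times\underline{\A}^m$, which is an $\A^1$-homotopy equivalence.
\end{proof}

We next show that $\tilde F$ and $F$ have the same underlying space. Let $\cO=\underline{\A}^1$, and write $\vphi'=\partial\vphi/\partial t$. Morphisms of curves preserve this derivative. We use the following subpresheaves of $\cO$:
\begin{align*}
J&=\{\vphi:\text{the zero locus of $\vphi$ is a configuration}\},\\
Q&=\{\vphi:\text{the zero locus of $\vphi'$ is a configuration}\},\\
E&=\{\vphi:\vphi'\text{ is a unit}\},\\
L_1&=\{\vphi:\vphi'\equiv1\bmod\vphi\}.
\end{align*}
We have $E\subset Q\subset J$ and $L_1\subset J$. The presheaf $L(C/S)=\cO(S)$ of \emph{linear functions} maps to each of them by $a\mapsto t+a$. For a presheaf $P$ over $\cO$, let $P^\times$ be the preimage of $\cO^\times$.

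\begin{prop}\label{prop:underlying}
The counit $u^*\tilde F\to F$ is an equivalence on underlying spaces.
\end{prop}
\begin{proof}
Fix $V\in\Sm_k$. The curve $\A^1_V/V$ represents $L\times V^{\mathrm c}$. By \eqref{eq:tilde}, the counit at $(\A^1_V,0)$ is therefore the composite
\[\cG(J\times\underline V,J^\times\times\underline V)\to\cG(L\times\underline V,L^\times\times\underline V)\to\cG(L\times V^{\mathrm c},L^\times\times V^{\mathrm c}).\]
The second map is an equivalence by Lemma~\ref{lem:label}, with $L$ marked by zero loci.

To treat the first map, we replace $\cG$ by $\cG(-\times\underline V)$. This presheaf is again $\A^1$-invariant. Germ equivalences and the maps of Lemma~\ref{lem:label} are still exact for it, since both classes are stable under product with $\underline V$. Put $\br P=\cG(P,P^\times)$. We must show that $\br J\to\br L$ is an equivalence.

\emph{Step 1. The presheaves $L$, $Q$, $J$, and $\cO$ are $\A^1$-contractible, and}
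\[\br\cO\simeq\br J\simeq\br Q,\qquad\br{L_1}\simeq\br L.\]
Linear homotopies contract $L$ and $\cO$. As in Lemma~\ref{lem:moving}, a homotopy $\vphi+\lambda v(t)$ compresses any finite part of $\Sing\cO(C)$ into $\Sing J(C)$, with $v$ given by Lemma~\ref{lem:gp}. For $Q$, apply that lemma to the derivatives and integrate the resulting polynomial. Since $J^\times=\cO^\times$, we obtain $\br\cO\simeq\br J$.

Now mark functions by their zero loci. A function in $J$ is nonconstant on each fiber near its zeros, so $Q\to J$ is an isomorphism on germs. Next, $L^h(C,D)$ and $L_1^h(C,D)$ are both empty unless $D$ is \'etale over the base. In that case, $L^h(C,D)$ consists of the single germ $\tau=t-t|_D$, defined on a neighborhood with base $D$, and $L_1^h(C,D)$ consists of all germs $\tau+\tau^2\psi$. Scaling $\psi$ shows that $L\to L_1$ is a germ equivalence. Proposition~\ref{prop:germ} gives the two remaining equivalences.

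\emph{Step 2. Mark $Q$ by critical loci, and mark products through their first factor. Then the diagonal maps}
\[Q\to Q\times\cO,\qquad\gamma:Q^\times\to Q\times\cO^\times\]
\emph{are exact.} The first is a deformation retract. For the second, consider the open subpresheaf
\[M=\{(\vphi,c):\vphi+c\text{ is a unit}\}\subset Q\times\cO.\]
The map $(\vphi,c)\mapsto(\vphi,\vphi+c)$ identifies $M$ with $Q\times\cO^\times$. Adding a constant does not move critical points, so $(\vphi,c)\mapsto(\vphi+c,c)$ identifies $M^{\mathrm c}$ with $Q^\times\times(\A^1)^{\mathrm c}$ as a marked presheaf. Under these identifications, $\gamma$ is the zero section $Q^\times\to M^{\mathrm c}$ followed by $M^{\mathrm c}\to M$. It is exact by Proposition~\ref{prop:germ} and Lemma~\ref{lem:label}. Note that $Q^\circ=E$.

\emph{Step 3. The map $\br Q\to\br L$ is surjective on components.} Newton's map $\nu(\vphi)=\vphi/\vphi'$ sends $E$ to $L_1$, preserves zero loci, and fixes linear functions. By Step 1, $\br E\to\br L$ therefore has a section.

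For $P=L,E,Q$, form the homotopy pushout
\[K(P)=L\sqcup_{L\times\cO^\times}(P\times\cO^\times).\]
The diagonal and the projection factor the inclusion of $P^\times$ as $P^\times\to K(P)\to P$. This gives a commutative diagram
\[\begin{CD}
\br Q@>>>\br E@>>>\br L\\
@VVV@VVV@VVV\\
\cG(K(Q),Q^\times)@>>>\cG(K(E),E^\times)@>>>\cG(K(L),L^\times).
\end{CD}\]
The right vertical map is an equivalence because $K(L)=L$. The left one is an equivalence because $L\to Q$ is an $\A^1$-equivalence, and hence so is $L\to K(Q)$. The lower left map is an equivalence because $\gamma$ is exact and $K(Q)$ is the pushout of $K(E)$ and $Q\times\cO^\times$ over $E\times\cO^\times$. So $\br E\to\br L$ factors through $\br Q\to\br L$, which proves the claim.

\emph{Step 4. The nonempty fibers of $\rho:\br\cO\to\br L$ are contractible.} Regard $P\times\cO$ as a presheaf over $\cO$ through its second factor. Taking fibers between the two cartesian squares of Step 2 gives a cartesian square
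\[\begin{CD}
\br{Q\times\cO}@>>>\br Q\\
@VVV@VVV\\
\br{E\times\cO}@>>>\br E.
\end{CD}\]
The top map is an equivalence by Step 1. So the bottom map has contractible fiber over the base point. Now consider the commutative diagram
\[\begin{CD}
L@>>>E@>{\nu}>>L_1\\
@VVV@VVV@VVV\\
L\times\cO@>>>E\times\cO@>{(\vphi,y)\mapsto y/\vphi'}>>\cO,
\end{CD}\]
whose first two vertical maps are diagonals. All maps preserve the subpresheaves $(-)^\times$. By Step 1, both horizontal composites become equivalences under $\br-$. Hence the fiber of $\br\cO\to\br{L_1}\simeq\br L$ over the base point is a retract of a contractible space.

Finally, the loop group $\Omega\,\cG(\cO^\times)$ acts on $\br\cO$ and on $\br L$, and $\rho$ is equivariant. Evaluation at $1$ retracts $\cG(\cO)\to\cG(\cO^\times)$, so this group acts transitively on the components of $\br\cO$. All nonempty fibers of $\rho$ are therefore equivalent to the fiber over the base point.

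By Steps 1, 3, and 4, the map $\br J\to\br L$ is an equivalence.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
It remains to pass from one point to an arbitrary configuration.

\begin{lem}\label{lem:conservative}
Let $Y\in\Ho$, and let $\alpha:u^*RY\to F$ be a map of configuration algebras. If $\alpha$ is an equivalence on underlying spaces, then it is an equivalence.
\end{lem}
\begin{proof}
We may take $Y$ connected. For configurations $D\subset Z$ on $C/S$ and $\sigma\in RY(C-D,Z-D)$, we show that $\alpha$ identifies the extensions of $\sigma$ across $D$ with those of $\alpha(\sigma)$. The case $Z=D$ is the lemma.

By (P), Lemma~\ref{lem:strat}, and a translation, we may assume that $D$ lies in $\Sigma=\{t=0\}$. By Lemma~\ref{lem:exact}, we may enlarge $Z$ to contain $\Sigma$. Applying (P) to $D\subset\Sigma$ reduces us to the case $D=\Sigma$.

We are now comparing two sheaves on $\Sigma$, so we may work Nisnevich locally. Since $\Sigma$ is \'etale over $S$, we may assume $\Sigma=S$. By Lemma~\ref{lem:surj}, we may assume that $\sigma$ extends to some $\bar\sigma\in RY(C,Z)$. By (F3) and excision, we may also assume that $C=\A^1_S$ and that $Z$ misses $\{t=1\}$.

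Pull $\bar\sigma$ back along $t\mapsto t+\lambda$, add the stationary point $t=0$ to its support, and restrict to $t\neq0$. We obtain a family of labelings $\sigma_\lambda$ with $\sigma_0=\sigma$, such that $\sigma_1$ is trivial near $t=0$. Axiom (A3), applied at $\lambda=0$ and $\lambda=1$, identifies the extensions of $\sigma$ with those of $\sigma_1$. By Lemma~\ref{lem:exact}, the latter form the space $RY(\A^1_S,0)$. The same identifications hold for $\alpha(\sigma_\lambda)$, compatibly with $\alpha$. So the map in question is $RY(\A^1_S,0)\to F(\A^1_S,0)$, which is an equivalence by hypothesis. The argument applies equally over every \'etale $S$-scheme.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:tilde}, restriction $u^*:\Alg(\Pair)\to\Alg(\Conf)$ has the right adjoint $F\mapsto\tilde F$. By Theorem~\ref{thm:pairs}, $\tilde F\simeq RY$ for some $Y$. The counit $u^*\tilde F\to F$ is then an equivalence by Proposition~\ref{prop:underlying} and Lemma~\ref{lem:conservative}.

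Theorem~\ref{thm:pairs} also shows that equivalences in $\Alg(\Pair)$ are detected on underlying spaces, so $u^*$ is conservative. Hence $u^*$ is an equivalence, and so is $u^*R:\Hc\to\Alg(\Conf)$. Since $\Omega_{\P^1}\kappa Y\simeq\Omega_{\P^1}Y$, the underlying spaces of configuration algebras are exactly the $\P^1$-loop spaces.

Finally, $u^*R\simeq u^*R\circ\kappa$ on $\Ho$, so the inverse equivalence is the left adjoint of $u^*R:\Ho\to\Alg(\Conf)$. As $RY(C,Z)$ is the space of pointed maps $C/(C-Z)\to Y$, this left adjoint is the colimit $BF$ in the statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:contraction}]
If $G$ is strongly $\A^1$-invariant, then its classifying space $K(G,1)$ is motivic, and $\Omega_{\P^1}K(G,1)=G_{-1}$. By Lemma~\ref{lem:generic} applied to $G$, an automorphism of a $G$-torsor that is the identity on a dense open subset is the identity. So $RK(G,1)$ is set-valued.

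Conversely, suppose that $X$ underlies a set-valued algebra. By Theorem~\ref{thm:main}, $X\simeq\Omega_{\P^1}Y$ for a connected $Y$. By (F4), $X\cong\pi_1\Omega_{\Gm}Y\cong(\pi_1Y)_{-1}$.
\end{proof}

\begin{rem}
The equivalence in Theorem~\ref{thm:main} fails over $\mathbb F_p$. Let $F=RK(\Gm,1)$, so that $F(C,Z)$ is the group of divisors supported on $Z$. Let $F'(C/S,Z)$ be the value of $F$ on the base change of $(C,Z)$ along the Frobenius of $S$. Frobenius commutes with \'etale base change, so $F'$ is a configuration algebra. The pullback $F\to F'$ is the identity of $\mathbb Z$ on underlying spaces, but it is multiplication by $p$ on the configuration $\{t^p=s\}$ over the $s$-line. Thus underlying spaces do not detect equivalences of configuration algebras in this case.
\end{rem}

\end{document}
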